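\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{defi}{\textbf{Definition}}[section]
\newtheorem{theo}[defi]{\textbf{Theorem}}
\newtheorem{lemma}[defi]{\textbf{Lemma}}
\newtheorem{prop}[defi]{\textbf{Proposition}}
\newtheorem{coro}[defi]{\textbf{Corollary}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\supp}{\mathrm{supp}\,}

\title{Nilpotent cusps in quasiconformal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize {\bf Abstract:} We prove that a relatively hyperbolic group is a geometrically finite, uniformly quasiconformal group of some round sphere exactly when its parabolic subgroups are virtually nilpotent. In particular, elementary discrete quasiconformal groups need not be virtually abelian: every finitely generated virtually nilpotent group occurs.

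We also realise the isometry group of every Hadamard manifold of pinched negative curvature as a quasiconformal group. This determines which connected Lie groups without compact normal subgroups are closed quasiconformal groups.\par}

\section{Introduction}

A group of homeomorphisms of the sphere $\Sp^n$, $n\geq 2$, is \emph{quasiconformal} if there is a $K$ such that all its elements are $K$-quasiconformal. These groups were introduced by F.~Gehring and B.~Palka \cite{GP}, and the discrete ones share the dynamics of Kleinian groups \cite{GM}. For $n=2$ they are conjugate to M\"obius groups, by a theorem of D.~Sullivan and P.~Tukia. This fails for $n\geq 3$, as shown by Tukia \cite{T1}, G.~Martin \cite{M1}, M.~Freedman and R.~Skora \cite{FS}, V.~Mayer \cite{May} and others. We refer to \cite{M2} for a survey.

It is much less clear how far a quasiconformal group can be from a M\"obius group \emph{algebraically}, when the dimension is left free (see the questions of M.~Kapovich in \cite{K1,K2}). The problem already arises at a single cusp. By Bieberbach's theorem, a discrete parabolic M\"obius group is virtually abelian. To our knowledge it was not known whether this holds for quasiconformal groups, and in particular whether the integer Heisenberg group is a discrete quasiconformal group.

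Let $\Gamma$ be a finitely generated group, hyperbolic relative to a finite family $\mathcal G$ of infinite finitely generated subgroups \cite{Bow}. We allow $\mathcal G=\{\Gamma\}$ and $\mathcal G=\emptyset$. A \emph{geometrically finite quasiconformal realisation} of $(\Gamma,\mathcal G)$ is an isomorphism of $\Gamma$ onto a discrete quasiconformal group whose limit set is equivariantly homeomorphic to the Bowditch boundary.

\begin{theo}\label{main}
The pair $(\Gamma,\mathcal G)$ has a geometrically finite quasiconformal realisation on some sphere if and only if all the groups in $\mathcal G$ are virtually nilpotent. In that case the realisation can be chosen to extend to a proper action on the real hyperbolic space by uniformly bi-Lipschitz homeomorphisms.
\end{theo}

\begin{coro}\label{elem}
A finitely generated group with no free subgroup of rank two is isomorphic to a discrete quasiconformal group if and only if it is virtually nilpotent.
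\end{coro}

The method also applies to continuous groups. By a \emph{pinched manifold} we mean a complete simply connected Riemannian manifold whose sectional curvature lies between two negative constants.

\begin{theo}\label{pinched}
The isometry group of a pinched manifold is isomorphic, as a topological group, to a closed quasiconformal group of some sphere.
\end{theo}

This covers the adjoint simple Lie groups of rank one and all their discrete subgroups. Closed quasiconformal groups are Lie groups, by a theorem of Martin (see \cite{M2}), and we obtain the following answer to the question of which ones occur.

\begin{coro}\label{lie}
A connected Lie group with no non-trivial compact normal subgroup is isomorphic to a closed quasiconformal group if and only if it is Gromov hyperbolic or has polynomial growth.
\end{coro}

Our starting point is the theorem of F.~Dahmani and A.~Yaman \cite{DY}: the groups in $\mathcal G$ are virtually nilpotent exactly when $\Gamma$ has a cusped space of bounded geometry. As they observed, this space then embeds in some $\HH^n$ by the theorem of M.~Bonk and O.~Schramm \cite{BS}. J.~Mackay and A.~Sisto \cite{MS} later obtained embeddings that respect the horoballs. These embeddings do not carry the action of $\Gamma$ to the ambient space, and this is what we have to achieve. The necessity of nilpotency is proved by the growth argument of \cite{DY} (see also \cite{H}), and we claim no novelty for it.

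\medskip

From a net in the cusped space we build a manifold $M$, whose points are essentially signed measures on the net. We show that the product of $M$ with a disc is bi-Lipschitz to a disc bundle over any convex set that the net approximates. Applied to the Bonk--Schramm embedding, this identifies a thickening of $M$ with a convex subset of a real hyperbolic space. An action on this subset extends outwards along the normals.

The cusps are the main difficulty. Orbits become arbitrarily dense there, so no net of bounded geometry is invariant, and $\Gamma$ does not act on $M$. We therefore apply the same result a second time, inside each cusp, to exchange $M$ for a smooth horoball on which the parabolic group does act. A Dehn filling provides the vector bundle that makes the two actions match.

Comparing manifolds after multiplication by a disc goes back to B.~Mazur \cite{Maz}. T.~Farrell and J.-F.~Lafont \cite{FL} used thickenings to make torsion-free hyperbolic groups act topologically on discs. Our construction gives no useful bound on the dimension of the sphere.

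\section{Preliminaries}

The words \emph{Lipschitz} and \emph{bi-Lipschitz} are understood locally, with a constant that does not depend on the point. For maps defined on convex sets, Lipschitz has its usual meaning. We write $\cong$ for a bi-Lipschitz homeomorphism, $\D^k$ for the closed unit ball of $\R^k$, and $\D(E)$ for the unit disc bundle of a Euclidean bundle or space $E$. Radial rescaling gives $\D(E\oplus E')\cong\D(E)\times\D(E')$, compatibly with orthogonal maps. The letter $K$ denotes a constant that may change from line to line.

We say that a geodesic space has \emph{bounded geometry} if, for each radius, the balls of that radius are covered by a bounded number of balls of radius $1$. Pinched manifolds have this property.

\begin{theo}[Bonk--Schramm \cite{BS}]\label{bs}
Let $X$ be a geodesic hyperbolic space of bounded geometry. After rescaling $X$, there are a closed convex set $C_0\subset\HH^n$ and a map $f:X\to C_0$ that preserves distances up to an additive constant, with $C_0$ in a bounded neighbourhood of $f(X)$.
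\end{theo}

\begin{lemma}\label{frame}
Over an open convex subset of a pinched manifold, a Euclidean bundle with a metric connection of bounded curvature has an orthonormal frame with bounded covariant derivative.
\end{lemma}

{\it Proof.} Transport a frame along the geodesics issued from a point $o$. Its derivative in a direction $\xi$, at distance $l$ from $o$, is at most $K\int_0^l|J(t)|\,dt$, where $J$ is the Jacobi field with $J(0)=0$ and $J(l)=\xi$. If the curvature is at most $-\kappa^2$, the normal part of $J$, which is the only one to contribute, is at most $|\xi|\sinh (\kappa t)/\sinh (\kappa l)$. Its integral is at most $|\xi|/\kappa$. $\square$

\smallskip

This applies to the tangent bundle. It also applies to a subbundle of a trivial Hilbert bundle whose orthogonal projection $\pi$ has bounded derivative, with the connection $\pi d$. In that case the frame is Lipschitz.

\begin{lemma}\label{flow}
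Let $\phi$ be a local flow on a metric space $\Omega$, such that $(t,\zeta)\mapsto\phi_t(\zeta)$ is Lipschitz for $t$ in any bounded interval. Let $F,G:\Omega\to[0,\infty)$ be Lipschitz, and denote by $\dot F,\dot G$ their upper right derivatives along orbits. Assume the following.

{\bf F1)} $\{G\leq1\}\subset\{F\leq1\}$, the function $G$ is bounded on $\{F\leq1\}$, and no orbit ceases to exist before leaving $\{F\leq 1\}$.

{\bf F2)} $\dot G\leq -G/K$ everywhere, and $\dot F\leq-1/K$ where $F\geq 3/4$.

Then $\{F\leq1\}\cong\{G\leq1\}$, by a map that depends only on $\phi,F,G$ and moves points along orbits for a bounded time.
\end{lemma}

{\it Proof.} Let $\zeta\in\{F\leq1\}$. If its orbit misses $\{G=1\}$, it lies in $\{G<1\}$, and we set $\beta=-\infty$. Otherwise it crosses $\{F=1\}$ at a unique time $\alpha\leq 0$ and $\{G=1\}$ at a unique time $\beta$. The difference $\theta=\beta-\alpha$ is non-negative, bounded, and constant on orbits. By F2, $\alpha$ and $\beta$ are Lipschitz where $\beta\geq-2$. Fix $\zeta$ if $\beta\leq-1$, and otherwise send it to $\phi_t(\zeta)$ with $t=(\beta+1)\theta/(\theta+1)$. On each orbit this maps the interval $-1\leq\beta\leq\theta$ affinely onto $-1\leq\beta\leq0$. The inverse has the same form, so both maps are Lipschitz. $\square$

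\begin{lemma}\label{ext}
Let $C_0\subset\HH^n$ be closed and convex, and $k\geq2$. Let $C$ and $C'$ be its closed $1$-neighbourhoods in $\HH^n$ and in $\HH^{n+k}$. Then $C\times\D^k\cong C'$, by a map at bounded distance from the projection to $C$.

Every action on $C'$ by uniformly bi-Lipschitz homeomorphisms extends to such an action on $\HH^{n+k}$, and so induces a quasiconformal group of the sphere at infinity. If the action is faithful on $\partial C'$, it is faithful on that sphere.
\end{lemma}

{\it Proof.} Use Fermi coordinates $(y,u)\in\HH^n\times\R^k$. For $|u|<2$ the metric is comparable to the product metric. Put $l=d(y,C_0)$ and $F=\max(l,|u|)$. The distance $G$ to $C_0$ satisfies $\cosh G=\cosh l\,\cosh|u|$. On $\{F<2\}$, consider the flow that moves $y$ towards its projection on $C_0$ and multiplies both $l$ and $u$ by $e^{-t}$. It is generated by a Lipschitz field, since the projection is $1$-Lipschitz. We have $\dot F=-F$ and $\dot G\sinh G\leq-(l^2+|u|^2)\leq-G^2/2$. Lemma \ref{flow} gives the first claim.

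For $\sigma\in\partial C'$, let $\sigma_t$ be the point at distance $t$ on the outer normal. This normal is a Lipschitz function of $\sigma$, and the geodesic flow expands by at most $e^t$. On the other hand, at distance $t$ the projection to $C'$ contracts by at least $\cosh t$. Hence, locally, $d(\sigma_t,\sigma'_{t'})$ is uniformly comparable to $e^td(\sigma,\sigma')+|t-t'|$. Homeomorphisms of $C'$ preserve $\partial C'$, and $\gamma\sigma_t=(\gamma\sigma)_t$ defines the required extension. It is classical that the boundary values are uniformly quasiconformal. Finally, distinct normals have distinct endpoints. $\square$

\section{Bounded geometry for spaces and disc bundles for convex sets}\label{sec3}

Let $X$ be a geodesic hyperbolic space of bounded geometry, rescaled as in Theorem \ref{bs}. Let $V\subset X$ be a \emph{net}: it is $1$-dense, and for each radius the number of its points in a ball of that radius is bounded.

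A \emph{target} with constant $a\geq 4$ consists of a pinched manifold $\cH$, a closed convex set $C_0\subset\cH$, and a map $f:V\to C_0$, such that $|d(fu,fv)-d(u,v)|\leq a$ and the $2$-neighbourhood of $C_0$ lies within $a-1$ of $f(V)$. We denote by $C$ the closed $1$-neighbourhood of $C_0$. Theorem \ref{bs} gives a target in $\HH^n$, with a constant $a$ \emph{that does not depend on $V$}. We fix this $a$ and put
$$A=2e^{3a},\qquad L=64A^3,\qquad R=4A^2L,\qquad S=2AR=L^2/8,\qquad r=2\log L .$$
Constants called $K$ may depend on $V$.

\medskip

{\bf A family of subspaces.} Let $\cR$ be the complex whose simplices are the subsets of $V$ of diameter at most $4r$. Its points are probability vectors $c=(c_v)$. A function on $\cR$ is called \emph{smooth} if it is smooth on every closed simplex, with derivatives of each order bounded independently of the simplex. For a simplex $\tau$, let $\hat\tau$ be its barycentre and $V_\tau$ the set of points of $V$ within $9r$ of $\tau$.

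The construction depends on two choices:
\begin{itemize}
\item a finite rank subbundle $E'$ of a trivial Hilbert bundle $\cR\times\cK'$, with smooth orthogonal projection;
\item for each simplex $\tau$, a linear isometric embedding $\iota_\tau:\R^{V_\tau}\to E'_{\hat\tau}$.
\end{itemize}
A constant bundle of large rank will always do. Put $k_0=\dim\cR+1$, $\cK=(\cK')^{k_0}$, and $H=\ell^2(V)\oplus\cK$. Vectors of $H$ are written $q=(p,z)$, and $\delta_v$ is the basis vector at $v$. Let
$$\chi_c(v)=\sum_{d(u,v)\leq5r}c_u .$$
We build a smooth family of isometric embeddings $O_c:(E'_c)^{k_0}\to H$ whose images $E_c$ satisfy
\begin{equation}\label{E}
\delta_v\in E_c\ \hbox{ if }\chi_c(v)=1,\qquad\quad \delta_v\perp E_c\ \hbox{ if }\chi_c(v)=0 .
\end{equation}

Take smooth functions $\varphi_\tau$ with $\sum\varphi_\tau^2=1$, where $\varphi_\tau$ is supported in the open star of $\hat\tau$ in the barycentric subdivision. To be definite, normalise the product of all $g(c_u)$ and $g(c_u-c_v)$, for $u\in\tau$ and $v$ in the link of $\tau$. Here $g$ is a fixed smooth function that vanishes near $(-\infty,0]$ and equals $1$ on $[k_0^{-2},\infty)$. At each $c$, at most one simplex of each dimension has $\varphi_\tau(c)\neq0$.

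Define $\sigma_v(c)\in (E'_c)^{k_0}$ as follows. Its component of index $\dim\tau$ is $\varphi_\tau(c)$ times the parallel transport of $\iota_\tau\delta_v$ along $[\hat\tau,c]$, with $\iota_\tau\delta_v=0$ for $v\notin V_\tau$. The vectors $\sigma_v(c)$ with $\chi_c(v)>0$ are orthonormal. Let $O_c$ rotate each of them towards $\delta_v$ by the angle $\theta_v=\pi\chi_c(v)/2$:
$$O_c(z)=z+\sum_v\langle z,\sigma_v\rangle\big((\cos\theta_v-1)\sigma_v+\sin\theta_v\,\delta_v\big).$$
This is smooth in $c$ and gives (\ref{E}). We denote by $\Pi_c$ the orthogonal projection on $E_c$.

\medskip

{\bf A manifold of measures.} For $q=(p,z)$ with $p$ finitely supported, and $x\in V$, put
$$\ell(q)=\sum_vp_v,\qquad \nu_x(q)=\sum_v|p_v|e^{d(x,v)}+|z|,\qquad \rho(q)=\sum_{u,v}|p_u||p_v|e^{d(u,v)}+L|z| .$$
Given a target and $y\in\cH$, put $\|q\|_y=\sum_v|p_v|\cosh d(fv,y)+|z|$. Then
\begin{equation}\label{comp}
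A^{-1}\nu_x\leq\|\cdot\|_y\leq A\,\nu_x\qquad\hbox{whenever }d(fx,y)\leq a .
\end{equation}

\begin{lemma}\label{centre}
If $\ell(q)=1$ and $\rho(q)\leq L^2$, then $\nu_x(q)\leq2AL$ for some $x\in V$.
\end{lemma}

{\it Proof.} Use the target in $\HH^n$, in the hyperboloid model. Write $\sum|p_v|f(v)=\mu y$ with $y\in C_0$ and $\mu>0$. Taking Lorentz products gives
$$\mu=\sum_v|p_v|\cosh d(fv,y),\qquad \mu^2=\sum_{u,v}|p_u||p_v|\cosh d(fu,fv)\leq e^aL^2 .$$
If $d(fx,y)\leq a$, then $\nu_x(q)\leq2e^{2a}\mu+|z|\leq AL+L$. $\square$

\smallskip

Let $\cU_x=\{q:\ \ell(q)=1,\ \nu_x(q)<S\}$, and let $\bar p_u=\sum_{d(v,u)\leq r}p_v$. For $q\in\cU_x$, the $\ell^1$-norm of $p$ outside $B(x,r)$ is less than $Se^{-r}=1/8$. Therefore
\begin{equation}\label{heavy}
\bar p_x>7/8,\qquad |\bar p_u|<1/8\ \hbox{ if }d(u,x)>2r .
\end{equation}

We now attach to $q$ a point of $\cR$ that ignores its distant coordinates. Fix a smooth function $h$ with $h=0$ on $(-\infty,1/2]$, $h'>0$ on $(1/2,\infty)$, and $h(1)=1$. For $q\in H$ with $\bar p_x>0$, define a point $c^x(q)$ of the simplex $V\cap B(x,2r)$ by $c^x(q)_u=h(\bar p_u/\mu)$, where $\mu>0$ is the unique number for which these coordinates add up to $1$. Note that $\mu\geq\bar p_x$.

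The map $c^x$ is invariant under positive scalings of $q$. It depends only on the restriction of $p$ to $B_x=V\cap B(x,3r)$. By the implicit function theorem it is smooth, with derivatives bounded uniformly in $x$ where $\bar p_x\geq1/2$. By (\ref{heavy}), on $\cU_x$ one obtains the same point if $u$ ranges over all of $V$. So the maps $c^x$ define a single map $c$ on $\bigcup\cU_x$. We set
$$Y=\Big\{q\in\bigcup_x\cU_x:\ q\in E_{c(q)}\Big\},\qquad M=\{q\in Y:\ \rho(q)\leq L^2\},$$
with the metric induced from $H$.

Write $\Pi^x(q)=\Pi_{c^x(q)}$. By (\ref{E}), $E_{c^x(q)}$ contains $\R^{B_x}$, and its vectors have $p$ supported in $B(x,7r)$. Decompose $q=q^\circ+w$, with $q^\circ\in\R^{B_x}$ and $w\perp\R^{B_x}$. The set
$$\hat Y^x=\{q\in H:\ \bar p_x>0,\ q\in E_{c^x(q)}\}$$
is given by the condition $w\in E_{c^x(q^\circ)}\ominus\R^{B_x}$. It is thus the total space of a vector bundle over a half-space of $\R^{B_x}$. In particular it is a submanifold of $H$, and it is a cone. The set $Y\cap\cU_x$ is open in $\hat Y^x\cap\{\ell=1\}$. It is also open in $Y$, because by (\ref{heavy}) nearby points of $Y$ are supported in $B(x,9r)$, where $\nu_x$ is continuous. Hence $Y$ is a manifold. Note that neither $Y$ nor $M$ depends on the target.

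\medskip

{\bf Two disc bundles.} Fix a target. By normalising a fixed bump function of $d(fx,y)$, we get a smooth partition of unity $(s_x)_{x\in V}$ on the open $2$-neighbourhood of $C_0$, with bounded gradients and $\supp s_x\subset B(fx,a)$. Then $s(y)=\sum s_x(y)\delta_x$ belongs to $M$, with $\rho(s(y))\leq A$ and $\|s(y)\|_y\leq A$. Let $\cT$ be the bundle with fibres $\cT_y=E_{c(s(y))}\cap\ker\ell$, and let $m$ be its rank. Its projection has bounded derivative, since the norm of $\ell$ on $E_{c(s(y))}$ is bounded and at least $1$. Consider
$$Z=\{(q,y)\in M\times C:\ \|q\|_y\leq R\}.$$

\begin{prop}\label{two}
{\rm (1)} There are a Lipschitz map $b:M\to C_0$, with $(q,b(q))\in Z$, and a homeomorphism $Z\cong\D(b^*T\cH)$ that preserves $q$.

{\rm (2)} There is a homeomorphism $Z\cong\D(\cT)$ over $C$ that preserves $y$.

Consequently $M\times\D^{\dim\cH}\cong C\times\D^m$. If this map sends $(q,\cdot)$ to $(y,\cdot)$, then $y$ lies at bounded distance from $f(\supp c(q))$.
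\end{prop}

{\it Proof.} If $\|q\|_y<2R$, $q\in Y$ and $d(fx,y)\leq a$, then $q\in\cU_x$ by (\ref{comp}), so that $\supp c(q)\subset B(x,2r)$. The last two sentences follow from this, from (1) and (2), and from Lemma \ref{frame}.

\smallskip

{\it Proof of (1).} For $q\in M$, the function $y\mapsto\|q\|_y$ has Hessian at least $\sum|p_v|\geq1$. Its unique minimum point $b(q)$ is therefore a Lipschitz function of $q$. It lies in $C_0$, because the projection to $C_0$ does not increase the distances to $f(V)$. By Lemma \ref{centre} and (\ref{comp}), the minimum is at most $R/2$.

Write $y=\exp_{b(q)}\xi$. On the set $|\xi|<2\sqrt R$, which contains $Z$, this change of coordinates is bi-Lipschitz by the usual Jacobi field estimates. Consider the flow $\xi\mapsto e^{-t}\xi$, with
$$F=\max\big(d(y,C_0),\ \|q\|_y/R\big),\qquad G=2|\xi| .$$
The function $F$ is convex along rays and at most $1/2$ at $\xi=0$, so $\dot F\leq1/2-F$. If $G\leq1$, then $F\leq e^{1/2}/2<1$. Lemma \ref{flow} proves (1).

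\smallskip

{\it Proof of (2).} We first shrink $Z$ to a thin neighbourhood of the graph of $s$. Let $\Omega=\{(q,y)\in Y\times C:\|q\|_y<2R\}$. We would like to move $q$ straight towards $s(y)$, but this direction is not tangent to $Y$, and we have to correct it.

Let $(q,y)\in\Omega$ and $d(fx,y)\leq a$, and write $q=q^\circ+w$ as above. The curve $t\mapsto q^\circ+t\delta_x+\Pi^x(q^\circ+t\delta_x)w$ lies in $\hat Y^x$. Its velocity at $t=0$ is $\delta_x+\eta$, where $\eta=(\partial_{\delta_x}\Pi^x)w$ satisfies $|\eta|\leq K|w|$. The vector $-w$ is also tangent to $\hat Y^x$. Moreover, if $\xi$ is tangent to this cone, then $\xi-\ell(\xi)q$ is tangent to $Y$. So, for a constant $\lambda>0$ to be chosen,
$$W^x(q)=(\delta_x-q)+\big(\eta-\ell(\eta)q\big)+\lambda\big(\ell(w)q-w\big)$$
is a vector field on $Y\cap\cU_x$. It is bounded and Lipschitz, uniformly in $x$. The field $W=\sum_xs_x(y)W^x$ defines a local flow on $\Omega$ that preserves $y$ and is Lipschitz for bounded times.

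Let $\Phi$ be one of the three functions $\rho$, $\|\cdot\|_y$ and $\|\cdot-s(y)\|_y$. Its right derivative $\Phi'(q;\xi)$ is sublinear in $\xi$, and is at most $K|\xi|$ for $\xi$ supported in $B(x,7r)$. We claim that
\begin{equation}\label{far}
\Phi'\big(q;\ \ell(w)q-w\big)\leq-|w| .
\end{equation}
Put $\omega=\sum_{v\notin B_x}|p_v|$, so that $|\ell(w)|\leq\omega$ and $|w|\leq\omega+|z|$. For the last two functions, since $s(y)$ is supported in $B_x$,
$$\Phi'(q;-w)=-\|w\|_y\leq-A^{-1}L^6\omega-|z|,\qquad \Phi'(q;\pm q)\leq2R .$$
For $\rho$, use that the points of $B(x,r)$ carry $\ell^1$-mass at least $7/8$ and are at distance at least $2r$ from $V\setminus B_x$. This gives
$$\rho'(q;-w)\leq-L^4\omega-|z|,\qquad \rho'(q;\pm q)\leq2S^2+LS\leq L^4/2 .$$
In all cases the left side of (\ref{far}) is at most $-\omega-|z|$, which proves the claim.

The middle term of $W^x$ contributes at most $K|w|$ to $\Phi'$, with $K$ independent of $\lambda$. We take $\lambda\geq K$. Then (\ref{far}) and sublinearity give $\Phi'(q;W)\leq\Phi'(q;s(y)-q)$. Expanding $\rho((1-t)q+t\delta_x)$ shows that $\rho'(q;\delta_x-q)\leq2\nu_x(q)-\rho(q)$. Hence, along the flow,
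$$\dot\rho\leq L^2/4-\rho,\qquad \tfrac{d}{dt}\|q\|_y\leq A-\|q\|_y,\qquad \tfrac{d}{dt}\|q-s(y)\|_y\leq-\|q-s(y)\|_y .$$
The fibres of $Z$ over $C$ are compact. So for every small $\epsilon>0$, Lemma \ref{flow} applies to $F=\max(\rho/L^2,\|q\|_y/R)$ and $G=\|q-s(y)\|_y/\epsilon$. It gives, over $C$,
$$Z\cong Z_\epsilon=\{(q,y)\in Y\times C:\ \|q-s(y)\|_y\leq\epsilon\}.$$

It remains to straighten $Z_\epsilon$. Write $s=s(y)$. For small $\xi\in\cT_y$, let $\psi_y(\xi)$ be the vector $\Pi_{c(s+\xi)}(s+\xi)$ divided by its value under $\ell$. The projection does not change the component in $\R^{B_x}$, so $\psi_y(\xi)\in Y$. It also fixes $s$, so $\psi_y(\xi)=s+\xi+O(|\xi|^2)$, with uniformly bounded second derivatives.

Conversely, let $q\in Y$ be close to $s$. Then $\Pi_{c(q)}:E_{c(s)}\to E_{c(q)}$ is an isomorphism close to the identity. If $q'$ is the preimage of $q$, then $q=\psi_y(q'/\ell(q')-s)$. Thus, for some $\epsilon_0>0$, the map $(\xi,y)\mapsto(\psi_y(\xi),y)$ is bi-Lipschitz from $\{|\xi|<\epsilon_0\}$ onto a set containing a uniform neighbourhood of the graph of $s$.

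Along the flow $\xi\mapsto e^{-t}\xi$, the derivative of $\psi_y(\xi)-s$ is $-(\psi_y(\xi)-s)+O(|\xi|^2)$. Hence $F=\|\psi_y(\xi)-s\|_y/\epsilon$ satisfies $\dot F\leq-F/2$, once $\epsilon_0$ is small. Choose $\epsilon'\ll\epsilon\ll\epsilon_0$ and $G=|\xi|/\epsilon'$. Lemma \ref{flow} gives $Z_\epsilon\cong\D(\cT)$ over $C$. $\square$

\medskip

{\bf Locality.} We shall need two features of this proof.

\smallskip

$\star$ No frame enters the definition of the maps in (1) and (2). Over a given $q$ or $y$, they are given by formulas that involve only the constants $\lambda,\epsilon,\epsilon'$, the metric of $\cH$, and the data $V,E',\iota$ within distance $20r$ of $\supp c(q)$, respectively of $\supp s(y)$. They therefore commute with every isometry that preserves these data.

$\star$ For the same reason the target need only be defined locally. Suppose that $X$ contains a horoball of a pinched manifold $\cH$, attached to the rest of $X$ along its horosphere. Then one can take $C_0=\cH$ and let $f$ be the inclusion, and (1) and (2) hold over the points of depth greater than $50r$.

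\smallskip

It is essential here that $r$ does not depend on $V$.

\section{Proof of Theorems \ref{main} and \ref{pinched}}

{\it Proof (of Theorem \ref{pinched}).} Let $X$ be a pinched manifold of dimension $j$. Build $M$ from any net and a constant bundle $E'$. There are two targets: the one in $\HH^n$, and $X$ itself. Proposition \ref{two} gives $M\times\D^n\cong C\times\D^m$ and $M\times\D^j\cong X\times\D^m$. Hence
$$X\times\D^{m+n}\cong M\times\D^{j+n}\cong C\times\D^{m+j}.$$
The isometry group of $X$ acts on the left side continuously, properly, isometrically, and faithfully on the boundary. By Lemma \ref{ext} it acts on $\HH^{n+m+j}$ by uniformly bi-Lipschitz homeomorphisms. This action is continuous and proper, and it is faithful at infinity. By properness, a divergent sequence of isometries has no subsequence whose boundary maps converge to a homeomorphism. So the action at infinity is an isomorphism onto a closed quasiconformal group. $\square$

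\medskip

For Theorem \ref{main} we need smooth horoballs. Metrics of the following kind are due to Z.~Shen \cite{Sh} and to I.~Belegradek and V.~Kapovitch \cite{BK}.

\begin{lemma}\label{horo}
Let $N$ be a non-trivial simply connected nilpotent Lie group, with Lie algebra $\mathfrak n$, and let $\Theta$ be a compact group of automorphisms of $N$. Then $\cH=N\times\R$ has a pinched metric $g_t+dt^2$, invariant under $N\rtimes\Theta$, with the following properties.

{\rm (i)} There is an equivariant isometry $T\cH=\cH\times U$, where $N\rtimes\Theta$ acts on $U=\mathfrak n\oplus\R$ through $\Theta$. Constant sections have bounded covariant derivative.

{\rm (ii)} For $t\geq0$, and uniformly in $t$, two points of $N$ are at bounded $g_t$-distance exactly when their word distance is $O(e^t)$.
\end{lemma}

{\it Proof.} Choose a $\Theta$-invariant inner product on $\mathfrak n$. Let $\mathfrak n_j$ be the orthogonal complement of the $(j+1)$-st term of the lower central series in the $j$-th. Let $g_t$ be the left invariant metric that multiplies lengths in $\mathfrak n_j$ by $h_j(t)=\kappa e^{-t}(1+e^t)^{1-j}$, where $\kappa$ is large.

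In the resulting orthonormal frame, the structure constants of $\mathfrak n$ are multiplied by $h_l/(h_ih_j)$, with $l\geq i+j$. These ratios and their derivatives are $O(1/\kappa)$. Also $u_j=-h_j'/h_j=1+(j-1)e^t/(1+e^t)$ is bounded, as is its derivative. This gives (i). It also shows that the curvature differs by $O(1/\kappa)$ from that of the same metric with $N$ abelian. In that case the curvature operator is diagonal, with entries $-u_iu_j$ and $u_j'-u_j^2$, which are bounded and at most $-1$. So $\cH$ is pinched.

For $t\geq0$, $h_j$ is comparable to $e^{-jt}$. As the structure constants are bounded, $\exp(\sum X_j)$ is at bounded $g_t$-distance from $1$ exactly when $|X_j|=O(e^{jt})$ for all $j$. By Guivarc'h's estimate \cite{Gu}, the word length of this element is comparable to $\max|X_j|^{1/j}$, up to an additive constant. This gives (ii). $\square$

\medskip

We also use the following two results.

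\smallskip

$\star$ (W.~L\"uck and B.~Oliver \cite[\S2]{LO}.) Let a discrete group act properly and cocompactly on a simplicial complex. Then there is an equivariant vector bundle whose fibre at each point is a non-zero multiple of the regular representation of the stabiliser.

$\star$ (D.~Osin \cite[Theorem 1.1]{O}.) Let $\Sigma\subset\Gamma$ be finite. If normal subgroups $P^0\lhd P$, for $P\in\mathcal G$, avoid a certain finite set of non-trivial elements, then $\Sigma$ and the groups $P/P^0$ inject in the quotient of $\Gamma$ by the normal closure of the $P^0$.

\medskip

{\it Proof (of Theorem \ref{main}, existence).} Assume that the groups in $\mathcal G$ are virtually nilpotent.

\smallskip

{\it The cusped space.} Each $P\in\mathcal G$ maps with finite kernel onto a cocompact lattice of a group $N\rtimes\Theta$, with $\Theta$ finite \cite{De}. Take a Cayley graph of $\Gamma$. For each coset $\gamma P$, take a copy of the horoball $N\times[0,\infty)$ of Lemma \ref{horo}, and join each $\gamma g$, $g\in P$, to the point $g\cdot(1,0)$ by an edge. The group $\Gamma$ acts properly on the resulting space $X$.

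In Bowditch's space, used in \cite{DY}, the horosphere of depth $t$ carries $e^{-t}$ times the word metric. So by Lemma \ref{horo}(ii) the natural map from that space to $X$ is an equivariant quasi-isometry. Thus $X$ is hyperbolic, and $\partial X$ is the Bowditch boundary. Moreover $X$ has bounded geometry, since the horoballs are pinched and the action on their complement is cocompact.

Rescale $X$ and fix $a$ and $r$ as in Section \ref{sec3}. Let $t$ now denote the depth in the rescaled horoballs, with $t=0$ outside them, and put $t_0=1000r$. The action on $\{t\leq t_0\}$ is cocompact. So we can choose a net $V\supset\Gamma$ whose intersection with $\{t\leq t_0\}$ is $\Gamma$-invariant. Call a simplex of $\cR$ \emph{shallow} if its vertices have depth at most $t_0-20r$. The shallow simplices form finitely many orbits and have finite stabilisers. Every other simplex lies in a single horoball.

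\smallskip

{\it The bundle.} The groups $P$ are residually finite. By Osin's theorem we can choose normal subgroups $P^0\subset\ker(P\to\Theta)$ of finite index in $P$, such that the groups $P/P^0$ and the stabilisers of the shallow simplices inject in the corresponding quotient $\bar\Gamma$.

Collapse to one vertex the part of $V$ lying in each horoball. The result is a $\Gamma$-set. Divide it by the kernel of $\Gamma\to\bar\Gamma$. The images of the simplices of $\cR$ form a complex $\bar\cR$, on which $\bar\Gamma$ acts properly and cocompactly. Take a L\"uck--Oliver bundle on $\bar\cR$. By cocompactness it embeds equivariantly in $\bar\cR\times\cK'$, with $\cK'$ a finite sum of copies of $\ell^2(\bar\Gamma)$. Its projection can be made smooth, by averaging with an invariant partition of unity and taking a spectral projection.

Let $E'$ be a large multiple of the pull-back of this bundle to $\cR$. For $\tau$ shallow, $E'_{\hat\tau}$ is a large multiple of the regular representation of the stabiliser of $\tau$. So we can choose the maps $\iota_\tau$ equivariantly for $\tau$ shallow. We choose the others arbitrarily.

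Over the simplices in a horoball $\cB$, the bundle $E'$ is constant. Its fibre $\Lambda_\cB$ is a large multiple of the regular representation of the relevant group $P/P^0$. It therefore splits orthogonally as $\Lambda_\cB=U_\cB\oplus U'_\cB$, where $U_\cB$ is the representation of Lemma \ref{horo}(i). We choose these splittings $\Gamma$-equivariantly.

Build $M$ from these data, and consider the disc bundle over $M$
$$\tilde M=\D(c^*E')\times\D^1 .$$

\smallskip

{\it The shape of $\tilde M$.} Use the target in $\HH^n$. By Lemma \ref{frame}, the bundle $y\mapsto E'_{c(s(y))}$ has a Lipschitz orthonormal frame over $C$. For $y=b(q)$, the points $c(s(y))$ and $c(q)$ lie in a common simplex. Parallel transport along the segment between them gives a Lipschitz orthonormal frame of $c^*E'$ over $M$. Hence $\tilde M$ is bi-Lipschitz, over $M$, to the product of $M$ with a disc. By Proposition \ref{two}, for some $k$,
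\begin{equation}\label{shape}
\tilde M\times\D^n\cong C\times\D^k .
\end{equation}

\smallskip

{\it The action on $\tilde M$.} For $q\in M$, put $t(q)=\sum c(q)_u\,t(u)$. Let $\cO$ be the open part of $\tilde M$ where $t(q)<t_0/2$. All the data that define $\cO$ are invariant, so $\Gamma$ acts on it isometrically.

Now let $\cB\subset\cH$ be one of the horoballs. Let $M_\cB$ be the set of $q\in M$ with $\supp c(q)\subset\cB$ and $t(q)>t_0/10$. We use $\cH$ as a local target, and denote by $Z_\cB$ the corresponding set $Z$ over $M_\cB$. By Lemma \ref{horo}(i) and Proposition \ref{two}(1), the part of $\tilde M$ over $M_\cB$ is
$$M_\cB\times\D(\Lambda_\cB)\times\D^1\ \cong\ M_\cB\times\D(U_\cB)\times\D(U'_\cB)\times\D^1\ \cong\ Z_\cB\times\D^1\times\D(U'_\cB).$$
On $Z_\cB$ we have $|t(y)-t(q)|\leq3r$. Let $\cO_\cB\subset\tilde M$ be the open set where $t(y)>t_0/4$. It consists of entire fibres over $y$, so Proposition \ref{two}(2) applies to it.

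The unit normal to $\cT_y$ in $E_{c(s(y))}$ on which $\ell$ is positive identifies $\cT_y\oplus\R$ with $E_{c(s(y))}$. The map $O_{c(s(y))}$ identifies the latter with $\Lambda_\cB^{k_0}$. Both identifications are Lipschitz in $y$. We obtain
\begin{equation}\label{cusp}
\cO_\cB\ \cong\ \{y\in\cB:\ t(y)>t_0/4\}\times\D(\Lambda_\cB^{k_0})\times\D(U'_\cB).
\end{equation}
We use the same constants $\lambda,\epsilon,\epsilon'$ for all horoballs, and the bi-Lipschitz constants in (\ref{cusp}) do not depend on $\cB$.

The net has disappeared from the right side of (\ref{cusp}), and $\Gamma$ acts isometrically on the disjoint union of these right sides. We transport this action to $\bigcup\cO_\cB$. By locality, the maps (\ref{cusp}) commute with the natural action of $\Gamma$ at all points of $\cO\cap\cO_\cB$, since only invariant data are involved there. So the overlap is invariant and the two actions agree on it. The open sets $\cO$ and $\cO_\cB$ cover $\tilde M$. Hence $\Gamma$ acts on $\tilde M$ by uniformly bi-Lipschitz homeomorphisms.

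This action is faithful, because $\Gamma$ permutes freely the points $\delta_\gamma\in M$, $\gamma\in\Gamma$. If $\gamma$ sends a point over $q$ to a point over $q'$, then $\supp c(q')$ is at uniformly bounded distance from $\gamma\cdot\supp c(q)$.

\smallskip

{\it Conclusion.} Let $\Gamma$ act trivially on the factor $\D^n$ in (\ref{shape}). The action is then faithful on the boundary, which contains $\tilde M\times\Sp^{n-1}$. Lemma \ref{ext} gives an action on $\HH^{n+k}$ by uniformly bi-Lipschitz homeomorphisms, which is faithful and quasiconformal at infinity. By the previous paragraph and the last assertion of Proposition \ref{two},
$$\sup_{\gamma\in\Gamma,\ x\in X}d\big(\gamma f(x),f(\gamma x)\big)<\infty .$$
So the action is proper, and the quasiconformal group is discrete. The boundary map of $f$ is an equivariant homeomorphism from $\partial X$ onto its limit set. $\square$

\medskip

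The converse statements remain. Let $G$ be a closed quasiconformal group of $\Sp^n$. Its elements extend to uniform quasi-isometries of $\HH^{n+1}$, which are unique up to a uniformly bounded distance \cite{Pa}. This quasi-action is quasi-conjugate to an isometric action on a geodesic space $X'$ quasi-isometric to $\HH^{n+1}$ \cite{Man}. By the compactness of normalised quasiconformal maps, a subset of $G$ is relatively compact exactly when it moves a base point $o\in X'$ a bounded distance. We use the classification of isometric actions on hyperbolic spaces as in \cite[\S3]{CCMT}. The next lemma is the argument of \cite{DY}.

\begin{lemma}\label{growth}
If $G$ is compactly generated and has no loxodromic element, it has polynomial growth.
\end{lemma}

{\it Proof.} If the orbits are bounded, $G$ is compact. Otherwise $G$ fixes a point at infinity, and the orbit of $o$ stays at bounded distance from a horosphere. If $g$ has word length $l$, then $o$ and $go$ are joined by a path of length at most $Kl$ that stays near this horosphere. Horospheres are exponentially distorted, so $d(o,go)\leq K\log(l+2)$.

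A ball of radius $j$ in $X'$ is covered by $Ke^{Kj}$ balls of a fixed radius, as in $\HH^{n+1}$. The elements that send $o$ into one of these lie in a left translate of a fixed compact set. So the word ball of radius $l$ has Haar measure bounded by a polynomial in $l$. $\square$

\medskip

{\it Proof (of Theorem \ref{main}, converse).} Suppose that a realisation is given, and let $P\in\mathcal G$. It acts properly on the complement of one point in the limit set. A loxodromic element has infinite order and fixes two limit points, so $P$ contains none. By Lemma \ref{growth} and Gromov's theorem \cite{Gr}, $P$ is virtually nilpotent. $\square$

\medskip

{\it Proof (of Corollary \ref{elem}).} Finite groups are M\"obius groups. For an infinite virtually nilpotent group, apply Theorem \ref{main} with $\mathcal G=\{\Gamma\}$. Conversely, a discrete convergence group that has a loxodromic element and no free subgroup of rank two is virtually cyclic \cite{T2}. If there is no loxodromic element, Lemma \ref{growth} and Gromov's theorem apply. $\square$

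\medskip

{\it Proof (of Corollary \ref{lie}).} We may assume that $G$ is non-trivial. If it has polynomial growth, then by V.~Losert's theorem \cite{Lo} it is a closed subgroup of some $N\rtimes\Theta$, with $\Theta$ a compact group of automorphisms of $N$. It is therefore a closed group of isometries of the manifold of Lemma \ref{horo}. If $G$ is hyperbolic and does not have polynomial growth, it is non-elementary. By Y.~Cornulier and R.~Tessera \cite{CT}, it then acts properly and transitively by isometries on a negatively curved homogeneous manifold. The kernel is compact, hence trivial. In both cases Theorem \ref{pinched} applies.

Conversely, let $G$ be a connected closed quasiconformal group. If it has no loxodromic element, Lemma \ref{growth} applies. Otherwise its limit set has at least two points. A connected Lie group has a closed cocompact solvable subgroup, and the orbits of this subgroup in $X'$ are at finite Hausdorff distance from those of $G$. Being solvable, this subgroup has a lineal or focal action, so its orbits are quasi-convex \cite[\S3]{CCMT}. Thus $G$ acts properly with quasi-convex orbits on a hyperbolic space, and it is hyperbolic. $\square$

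\end{document}
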